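\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\SI}{SI}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Cox}{Cox}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\coker}{coker}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
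\newcommand{\OO}{\mathcal{O}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\git}{/\!\!/}
\newcommand{\dv}{\underline{\dim}\,}

\title[Semi-Invariant Rings and Finiteness of Quiver Moduli]{Semi-Invariant Rings: Orbits of Any Codimension and Finiteness of Quiver Moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Q$ be a quiver and $\beta$ a dimension vector, over an algebraically closed field of characteristic zero. We prove that, as $Q$, $\beta$ and the weight vary, only finitely many varieties of each dimension occur as moduli spaces of semistable representations. We deduce the structure of the ring of semi-invariants $\SI(Q,\beta)$ when the maximal orbits have any codimension $c$. It is obtained from one of finitely many rings, depending only on $c$, by factoring prescribed elements into new variables and adjoining free variables. For acyclic quivers we determine these rings when $c\le 2$. Finally, still for acyclic quivers, we show that a weight space of dimension $N$ gives a moduli space of dimension at most $\max(N-1,2N-6)$. The case $N=3$ proves a conjecture of Chindris.
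\end{abstract}

\maketitle

\section{Introduction}
Throughout, $\K$ is an algebraically closed field of characteristic zero and $Q=(Q_0,Q_1)$ is a finite quiver without relations. Loops and oriented cycles are allowed unless $Q$ is said to be acyclic. For a dimension vector $\beta$, the group $\GL_\beta$ acts on the affine space $\rep_\beta(Q)$. We write $c(\beta)$ for the codimension of the orbits of maximal dimension, and $\SI(Q,\beta)$ for the ring of semi-invariants. To a weight $\theta$, King \cite{King} attached the moduli space of $\theta$-semistable representations
\[
\M(Q,\beta,\theta)=\Proj\Big(\bigoplus_{n\ge0}\SI(Q,\beta)_{n\theta}\Big).
\]

The structure of $\SI(Q,\beta)$ is known when $c(\beta)$ is small. If $c(\beta)=0$, it is a polynomial ring by the theorem of Sato and Kimura \cite{SK}. If $Q$ is acyclic and $c(\beta)=1$, it is a polynomial ring or a hypersurface by work of Paquette and Weyman \cite{PW}. Paquette, Prasad and Wehlau \cite{PPW} obtained complete intersections for all factorial components of module varieties whose maximal orbits have codimension one. They observed that structural results seem hard to obtain once the codimension is at least two.

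On the geometric side, Domokos \cite{Dom} asked how many projective varieties of a given dimension are quiver moduli spaces. Finiteness is known for thin dimension vectors \cite{DJ} and for stable dimension vectors in the fundamental set \cite{Dom}. It is also known for the local singularity types \cite{BLV}. The difficulty in general is that moving a root into the fundamental set requires reflections at vertices which are neither sinks nor sources. Our first result has no restriction on the data.

\begin{thmx}\label{ThmA}
For every $d\ge 0$, the moduli spaces $\M(Q,\beta,\theta)$ of dimension $d$, for all quivers, dimension vectors and weights, fall into finitely many isomorphism classes.
\end{thmx}

We regard a representation of $Q$ as a graded module over the preprojective algebra. The reflection functors of Nakajima and Maffei \cite{Nak,Maf} are then available at every vertex where they are needed. A version of Theorem~\ref{ThmA} which keeps track of the boundary describes the semi-invariant ring in every codimension.

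\begin{thmx}\label{ThmB}
For every $c\ge0$ there is a finite list of finitely generated algebras $S$, each with distinguished elements $t_1,\dots,t_s$, with the following property. For every $Q$ and $\beta$ with $c(\beta)=c$, there are a member of the list and integers $r_i\ge1$, $\ell\ge0$ such that
\[
\SI(Q,\beta)\cong
\frac{S[\,x_{ij},\,y_1,\dots,y_\ell\mid 1\le i\le s,\ 1\le j\le r_i\,]}{(\,x_{i1}\cdots x_{ir_i}-t_i\mid 1\le i\le s\,)}.
\]
In particular, $\SI(Q,\beta)$ has a presentation with at most $\dim\SI(Q,\beta)+b(c)$ generators and at most $b(c)$ relations, where $b(c)$ depends only on $c$.
\end{thmx}

The algebra $S$ is the Cox ring of a quiver moduli space of dimension $c$. Conditions under which a semi-invariant ring is itself a Cox ring are given in \cite{HK,BCS}, and presentations of the above shape occur for varieties with a torus action in \cite{HS}. Theorem~\ref{ThmB} fails for quivers with relations: the factorial components in \cite[Example~3]{PPW} have $c=1$ and need arbitrarily many relations.

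In the first new case we can name the algebras $S$.

\begin{thmx}\label{ThmC}
The two-dimensional moduli spaces of acyclic quivers are exactly the del Pezzo surfaces of degree at least five. If $Q$ is acyclic and $c(\beta)=2$, then $S$ is a polynomial ring or the Pl\"ucker ring of $\Gr(2,5)$. The ring $\SI(Q,\beta)$ is a complete intersection in the first case and not in the second.
\end{thmx}

Finally, we fix the dimension $N$ of one weight space instead of the codimension of the orbits. For acyclic $Q$ and $N=0,1,2$, the number $N$ determines the dimensions of the weight spaces for all multiples of the weight. These are the saturation theorem \cite{DW00}, the generalized Fulton conjecture \cite{DW11} and a theorem of Sherman \cite{She}. We treat every $N$.

\begin{thmx}\label{ThmD}
Let $Q$ be acyclic and suppose that $N=\dim_\K\SI(Q,\beta)_\sigma\ge1$.
\begin{enumerate}
\item We have $\dim\M(Q,\beta,\sigma)\le\max(N-1,\,2N-6)$.
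\item For each $N$, only finitely many graded algebras $\bigoplus_{n\ge0}\SI(Q,\beta)_{n\sigma}$ occur, up to isomorphism.
\item If $N=3$, then $n\mapsto\dim_\K\SI(Q,\beta)_{n\sigma}$ is either $2n+1$ or $\binom{n+2}{2}$.
\end{enumerate}
\end{thmx}

The factor $2$ in (1) is optimal. Part (3) was conjectured by Chindris \cite[Conjecture~1.1]{Pra}, as the quiver version of a conjecture of King, Tollu and Toumazet \cite{KTT}. It was proved for rectangular Kostka coefficients by Prasad \cite{Pra} and for all Kostka coefficients by Garber, Pak and Slonim \cite{GPS}. The latter paper also has a finiteness theorem for stretched Kostka polynomials.

\section{Preliminaries}

We collect here the notation and the known results that we use. An arrow $a$ has tail $ta$ and head $ha$. The Euler form is
\[
\langle\alpha,\beta\rangle=\sum_{x\in Q_0}\alpha_x\beta_x-\sum_{a\in Q_1}\alpha_{ta}\beta_{ha}.
\]
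We put $(\alpha,\beta)=\langle\alpha,\beta\rangle+\langle\beta,\alpha\rangle$, and write $e_x$ for the standard basis of $\Z^{Q_0}$. The path algebra is hereditary. Hence $\Ext^1(V,X)=0$ implies $\Ext^1(K,C)=0$ for every subrepresentation $K$ of $V$ and every quotient $C$ of $X$.

Let $\ext(\alpha,\beta)$ be the generic dimension of $\Ext^1$. We write $\gamma\hookrightarrow\beta$ if every representation of dimension $\beta$ has a subrepresentation of dimension $\gamma$. A general representation has subrepresentations of these dimensions only. Schofield \cite{Sch92} proved the following.
\begin{itemize}
\item[(S1)] $\gamma\hookrightarrow\beta$ if and only if $\ext(\gamma,\beta-\gamma)=0$.
\item[(S2)] $\ext(\alpha,\beta)=\max\{-\langle\alpha',\beta\rangle\mid\alpha'\hookrightarrow\alpha\}$.
\item[(S3)] $\ext(\alpha,\beta)=-\langle\kappa,\zeta\rangle$, where $\kappa$ and $\zeta$ are the dimension vectors of the kernel and cokernel of a general map between general representations of dimensions $\alpha$ and $\beta$.
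\item[(S4)] An isotropic Schur root is indivisible.
\end{itemize}

A weight $\theta$ is a linear form on $\Z^{Q_0}$. The weight space $\SI(Q,\beta)_\theta$ consists of the polynomials $f$ with $g\cdot f=\prod_x\det(g_x)^{\theta_x}f$. A representation $V$ with $\theta(V)=0$ is \emph{semistable} if $\theta(W)\le0$ for all subrepresentations $W$. It is \emph{stable} if $V\neq 0$ and the inequality is strict for $0\ne W\ne V$. We call $\beta$ (semi)stable if a general representation of dimension $\beta$ is.

Let $\beta$ be $\theta$-semistable, let $U\subseteq\rep_\beta(Q)$ be the semistable locus, and put $\M=\M(Q,\beta,\theta)$. By \cite{King} there is a good quotient $\pi:U\to\M$. The variety $\M$ is normal with rational singularities \cite{Bou}. It is projective over the affine variety $\M(Q,\beta,0)$, which is a point if $Q$ is acyclic. The weight $\theta$ descends to an ample line bundle $\OO(1)$, and
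\[
H^0(\M,\OO(n))=\OO(U)_{n\theta}=\SI(Q,\beta)_{n\theta}\qquad(n\ge0).
\]
If $\beta$ is stable, then it is a Schur root and $\dim\M=c(\beta)=1-\langle\beta,\beta\rangle$.

A point $\xi\in\M$ is represented by a sum $V=\bigoplus V_l^{m_l}$ with the $V_l$ stable and pairwise non-isomorphic. The lists $(m_l,\dv V_l)_l$ divide $\M$ into finitely many strata, and we write $\M^\circ$ for the open one. If $\beta$ is stable, then $\M^\circ$ is the stable locus. We use Luna's slice theorem in the following form \cite{LP,AL}.
\begin{itemize}
\item[(L)] Let $H=\prod\GL_{m_l}$ and $E=\Ext^1(V,V)$, which is the representation space of a quiver with dimension vector $(m_l)$. \'Etale locally at $\xi$, the map $\pi$ is $\GL_\beta\times^HE\to E\git H$, and the stratum of $\xi$ corresponds to $E^H$.
\end{itemize}
In particular, over $\M^\circ$ the map $\pi$ is smooth with irreducible fibres. We also recall that the invariants of a quiver are generated by traces along oriented cycles \cite{LP}.

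For acyclic quivers the next lemma goes back to \cite{DW11}.

\begin{lem}\label{product}
There are $\theta$-stable dimension vectors $\beta_i$, with $\M_i=\M(Q,\beta_i,\theta)$ of positive dimension, such that $\M\cong\prod_i\Sym^{m_i}\M_i$. The open set $\M^\circ$ corresponds to the tuples of pairwise distinct stable points.
\end{lem}
\begin{proof}
Suppose that a point of $\M^\circ$ has $m_i$ stable summands of dimension $\beta_i$, where the $\beta_i$ are distinct. The direct sum gives a morphism $\prod\Sym^{m_i}\M_i\to\M$. By the Jordan--H\"older theorem it has finite fibres and is bijective over $\M^\circ$.

The corresponding map for the weight $0$ is a homogeneous map of affine cones. It sends only the vertex to the vertex, because summands of a nilpotent representation are nilpotent. So that map is finite, and our morphism is proper. It is therefore finite and birational, and it is an isomorphism since $\M$ is normal. We now drop the factors which are points.
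\end{proof}

We will also use Hopf's lemma: nonzero finite-dimensional subspaces $A,B$ of an integral domain over $\K$ satisfy $\dim AB\ge\dim A+\dim B-1$.

\section{Moduli Spaces of a Given Dimension}

Until Subsection~\ref{main3}, we assume that $\beta$ is $\theta$-stable and that $\M$ has dimension $d\ge1$. In this section, \emph{bounded} means bounded in terms of $d$ alone.

\subsection{Graded Modules and Reflections}
Let $\overline Q$ be the double of $Q$, with involution $a\mapsto a^*$. Put $\epsilon(a)=1$ for $a\in Q_1$ and $\epsilon(a)=-1$ otherwise. Fix a function $\deg:\overline Q_1\to\Z$ with $\deg a+\deg a^*=1$. A \emph{graded module} is a finite-dimensional representation of $\overline Q$ on graded spaces $V_x=\bigoplus_nV_{x,n}$, such that $V(a)$ is homogeneous of degree $\deg a$ and
\[
\sum_{ha=x}\epsilon(a)V(a)V(a^*)=0\qquad(x\in Q_0).
\]
The graded modules of graded dimension $\gamma=(\gamma_{x,n})$ form an affine scheme $\Lambda$, on which $G=\prod\GL_{\gamma_{x,n}}$ acts. We write $\alpha_x=\sum_n\gamma_{x,n}$. A rational weight $\theta$ with $\theta(\alpha)=0$ defines open subsets $\Lambda^s\subseteq\Lambda^{ss}$, by testing graded submodules. Graded modules are representations of a quiver with relations on the vertex set $Q_0\times\Z$, so King's results apply to them.

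\begin{defn}
A \emph{model} of $\M$ is a quadruple $(Q,\deg,\gamma,\theta)$ such that
\begin{enumerate}
\item $\Lambda^{ss}$ is smooth and irreducible;
\item $\Lambda^{ss}\git G\cong\M$, and the image of $\Lambda^s$ is $\M^\circ$;
\item $(\alpha,\alpha)=2-2d$, and $\alpha$ is indivisible if $d=1$.
\end{enumerate}
\end{defn}

A model exists. Take $\deg a=0$ for $a\in Q_1$ and place $\beta$ in degree zero. Then $\Lambda=\rep_\beta(Q)$, and the last condition holds by (S4).

For a vertex $x$ without loops, let $s_x(\alpha)=\alpha-(\alpha,e_x)e_x$. The next lemma is the graded form of the reflection isomorphisms of \cite{Nak,Maf}.

\begin{lem}\label{reflect}
Suppose that a model has no loop at $x$ and that $\theta_x\ne0$. Then there is a model on the same quiver with dimension vector $s_x\alpha$ and weight $\theta'=\theta\circ s_x$.
\end{lem}
\begin{proof}
Let $\widetilde V=\bigoplus_{ha=x}V_{ta}$, graded by $\widetilde V_n=\bigoplus V_{ta,\,n-\deg a}$. The arrows at $x$ give maps
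\[
u=(V(a^*))_a:V_x\to\widetilde V,\qquad v=(\epsilon(a)V(a))_a:\widetilde V\to V_x
\]
of degrees $1$ and $0$. The relation at $x$ is $vu=0$. The relations at the other vertices involve $u$ and $v$ only through $uv$.

If $u$ is injective, define $V'$ by replacing $V_x$ with $V'_x=\coker u$. Let $v'$ be the projection, and define $u'$ by $u'v'=uv$. Then $V'$ is a graded module with $v'$ surjective. Conversely, from such a $V'$ we recover $V$ by taking $V_x=\ker v'$, with its degrees shifted by one. These constructions are mutually inverse, and they work for families over any base scheme.

Assume that $\theta_x>0$, so that $\theta'_x<0$. A $\theta$-semistable module has $u$ injective, and a $\theta'$-semistable module has $v'$ surjective. Let $W$ be a submodule of $V$. Enlarging $W_x$ to $u^{-1}(\widetilde W)$ gives a submodule, and strictly increases $\theta(W)$ unless $W$ is unchanged. So stability and semistability may be tested on the submodules with $W_x=u^{-1}(\widetilde W)$. In the same way, for $V'$ they may be tested on the submodules with $W'_x=v'(\widetilde{W'})$.

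Both kinds of submodule correspond to the same data. These are the families $(W_y)_{y\ne x}$ which are preserved by the arrows away from $x$ and satisfy $uv(\widetilde W)\subseteq\widetilde W$. The correspondence sends $0$ to $0$ and $V$ to $V'$. The exact sequence $0\to W_x\to\widetilde W\to W'_x\to0$ gives $\dv W'=s_x\dv W$, and so $\theta'(W')=\theta(W)$.

Hence the two quotient stacks $[\Lambda^{ss}/G]$ are isomorphic, and their stable loci correspond. Smoothness, irreducibility and the good quotient depend only on this stack, since the groups are connected. If $\theta_x<0$, we use the inverse construction.
\end{proof}

\begin{lem}\label{fundamental}
There is a model in which $Q$ is connected, and $\alpha_x>0$ and $(\alpha,e_x)\le0$ for every vertex $x$.
\end{lem}
\begin{proof}
Choose a model with $\sum\alpha_x$ minimal, and delete the vertices with $\alpha_x=0$. The quiver is connected because a stable module $V$ exists.

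Suppose that $(\alpha,e_x)>0$. Then $x$ has no loop, and $\theta_x=0$ by minimality and Lemma~\ref{reflect}. Since $(\alpha,\alpha)\le0$, we have $\alpha\ne e_x$. So $V$ has no submodule or quotient of dimension $e_x$. Thus $u$ is injective and $v$ is surjective. As $vu=0$, we get $\dim\widetilde V\ge2\alpha_x$. This says $(\alpha,e_x)\le0$, a contradiction.
\end{proof}

\subsection{Chains}
Fix a model as in Lemma~\ref{fundamental}. Call a vertex $x$ \emph{linear} if it has no loop, has valence two, and $\alpha$ takes the value $\alpha_x$ at its neighbours. If every vertex has this property, then the graph is a cycle, and we declare one vertex to be non-linear. The linear vertices then span a disjoint union of paths, which we call \emph{chains}. Results close to the next lemma are in \cite{HO,Dom}.

\begin{lem}\label{shape}
The entries of $\alpha$, the valences, the number of non-linear vertices and the number of chains are bounded.
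\end{lem}
\begin{proof}
Put $r_x=-(\alpha,e_x)\ge0$, so that $\sum\alpha_xr_x=2d-2$. The sum of the values of $\alpha$ at the neighbours of $x$, counted with multiplicity, is $2\alpha_x+r_x$. If $d=1$, then $Q$ is extended Dynkin, possibly a single loop, and $\alpha$ is its minimal imaginary root. The statement is clear in that case.

Let $d\ge2$, put $b=6d-6$, and let $P=\{x\mid r_x>0\}$. Call a vertex \emph{marked} if it lies in $P$ or is adjacent to $P$. We have $\sum_{x\in P}(2\alpha_x+r_x)\le b$. So there are at most $2b$ marked vertices, and $\alpha\le b$ on them.

There are at most $b$ connected components $D$ of $Q\setminus P$, and each contains a marked vertex. The numbers $(\alpha|_D,e_x)$, for $x\in D$, are non-negative and not all zero. Hence $D$ is a Dynkin diagram \cite[Chapter~4]{Kac}. Along an edge of $D$, the value of $\alpha$ changes by a factor of at most $2$.

We claim that $\alpha\le16b$. Among the vertices where $\alpha$ is maximal, choose $x$ closest to the marked set. We may assume that $x$ is unmarked. The next vertex $x'$ on a shortest path to the marked set has $\alpha_{x'}<\alpha_x$. Since $r_x=0$, the vertex $x$ has at least three neighbours, so it is the branch vertex of its component $D$. If $D$ has a marked vertex within distance $4$ of $x$, the claim follows. Otherwise $D$ has type $\mathbb D$, and two neighbours of $x$ are unmarked leaves with value $\alpha_x/2$. The third neighbour must be $x'$, and it has value $\alpha_x$. This is a contradiction.

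The valences are now bounded. Each $D$ has at most four unmarked vertices whose valence is not two. So the unmarked vertices of valence two form a bounded number of paths. Along each of them $\alpha$ is an arithmetic progression. Such a path consists of linear vertices or has bounded length. The lemma follows.
\end{proof}

The reflections at the linear vertices fix $\alpha$ and generate a finite Weyl group. By Lemma~\ref{reflect}, we may therefore assume that $\theta_x\ge0$ for all linear $x$. Perturb $\theta$ slightly to a rational weight $\theta^+$ with $\theta^+(\alpha)=0$ and $\theta^+_x>0$ for all linear $x$. Its semistable locus $\Lambda^+$ satisfies
\[
\Lambda^s\subseteq\Lambda^+\subseteq\Lambda^{ss}.
\]

Consider a chain with vertices $0,\dots,L$, on which $\alpha$ has the value $m$. We shift the gradings at its vertices, change $\deg$ accordingly, and change the signs of some arrows. The maps along the chain then become $a_j:V_{j-1}\to V_j$ of degree $0$ and $b_j:V_j\to V_{j-1}$ of degree $1$, with
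\[
a_jb_j=b_{j+1}a_{j+1}\qquad(0<j<L).
\]

\begin{lem}\label{stretch}
After removing a bounded number of vertices, the chain can be divided into a bounded number of intervals, called \emph{stretches}, with the following property. On a stretch there are decompositions $V_j=V'_j\oplus V''_j$ into sums of homogeneous components, depending only on $\gamma$. They are respected by the arrows of the stretch, and for every $V\in\Lambda^+$ these arrows induce isomorphisms
\[
a_j:V'_{j-1}\to V'_j,\qquad b_j:V''_j\to V''_{j-1}.
\]
\end{lem}
\begin{proof}
Let $V\in\Lambda^+$ and $0<j<L$. Since $\theta^+_j>0$, we have $\ker b_j\cap\ker a_{j+1}=0$. By the relation at $j$, the map $b_j$ embeds $\ker a_{j+1}$ in $\ker a_j$. Likewise $a_{j+1}$ embeds $\ker b_j$ in $\ker b_{j+1}$. Let $A$ and $B$ be the sets of degrees occurring in $V_L$ and $V_0$ respectively. By iteration,
\begin{equation}\label{kernels}
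\begin{aligned}
\ker a_{j+1}\cap V_{j,n}\ne0&\ \Longrightarrow\ n+j\in B&&(0\le j<L),\\
\ker b_j\cap V_{j,n}\ne0&\ \Longrightarrow\ n\in A&&(0<j\le L).
\end{aligned}
\end{equation}

Put $A'=A-\{0,\dots,m-1\}$ and $B'=B-\{0,\dots,m-1\}$. Each has at most $m^2$ elements. Take $j<L$ and $0\ne w\in V_{j,n}$, and let $r$ be maximal with $w'=(b_{j+1}a_{j+1})^rw\ne0$. Then $r<m$, because these vectors have distinct degrees. Either $a_{j+1}w'=0$, or $a_{j+1}w'$ is a nonzero element of $\ker b_{j+1}$. By \eqref{kernels}, we get $n\in A'\cup(B'-j)$.

Call $j$ \emph{regular} if $j<L$ and $A'\cap(B'-j)=\emptyset$. At most $m^4+1$ indices are not regular. For regular $j$, let $V'_j$ and $V''_j$ be the parts of $V_j$ with degrees in $A'$ and in $B'-j$.

Suppose that $j-1$ and $j$ are regular. Comparing degrees shows that $a_j$ and $b_j$ respect the decompositions. By \eqref{kernels}, $a_j$ is injective on $V'_{j-1}$ and $b_j$ is injective on $V''_j$. So $\dim V'_j$ is non-decreasing on an interval of regular indices, and it jumps at most $m$ times there. We take as stretches the maximal intervals of regular indices on which $\dim V'_j$ is constant.
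\end{proof}

Let $Y\subseteq\Lambda$ be the closed subscheme where the isomorphisms of Lemma~\ref{stretch} are identity matrices, for all stretches of all chains. Let $H\subseteq G$ be the subgroup which preserves these identifications. Then
\begin{equation}\label{induced}
\Lambda^+\cong G\times^H(Y\cap\Lambda^+).
\end{equation}

\begin{prop}\label{finitelist}
Up to isomorphism there are finitely many possibilities, depending only on $d$, for the group $H$, the $H$-scheme $Y$, and its open subsets $Y\cap\Lambda^+$ and $Y\cap\Lambda^s$.
\end{prop}
\begin{proof}
On $Y$, all spaces of a stretch are identified with one space $T'\oplus T''$, and we have $a_j=1\oplus y_j$ and $b_j=x_j\oplus1$. The relations at the interior vertices of the stretch say exactly that $x_j=x$ and $y_j=y$ do not depend on $j$.

By Lemmas~\ref{shape} and~\ref{stretch}, a bounded number of nonzero homogeneous components remain after these identifications. They have bounded dimensions, and $H$ is the product of their general linear groups. A point of $Y$ is given by a bounded number of matrices between these components. These matrices satisfy a bounded number of equations. Each equation is a signed sum of a bounded number of terms, and each term is one of the matrices or a product of two. So there are finitely many pairs $(H,Y)$.

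For a graded dimension vector $\delta$, let $Y_\delta$ be the set of points of $Y$ which have a submodule of dimension $\delta$. The two open subsets are complements of unions of sets $Y_\delta$. So it is enough to show that the $Y_\delta$ come from a finite list.

On a stretch, a submodule is a sequence of graded subspaces $W_j=W'_j\oplus W''_j$ of $T'\oplus T''$ with
\[
(1\oplus y)W_{j-1}\subseteq W_j,\qquad(x\oplus1)W_j\subseteq W_{j-1}.
\]
The $W'_j$ increase and the $W''_j$ decrease. If $Y_\delta\ne\emptyset$, then $\delta$ therefore divides the stretch into at most $m+1$ runs, on each of which $W_j$ must be constant. Shortening every run to length at most two does not change the conditions. Hence $Y_\delta$ is defined by the existence of a bounded number of subspaces of given dimensions, subject to a bounded number of inclusions under the given matrices. There are finitely many such definitions.
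\end{proof}

\subsection{Main Result}\label{main3}
The following statement contains Theorem~\ref{ThmA}.

\begin{thm}\label{pairs}
For every $d$ there are finitely many pairs $(\M,\M^\circ)$ with $\dim\M=d$, up to isomorphism.
\end{thm}
\begin{proof}
By Lemma~\ref{product} we may assume that $\beta$ is stable and $d\ge1$. We use the model constructed above. Let $Y_0$ be the closure of $Y\cap\Lambda^+$ in $Y$, with its reduced structure.

The map $\Lambda^+\git G\to\M$ is proper, since both spaces are projective over $\Lambda\git G$. It is an isomorphism over $\M^\circ$, and $\M$ is normal. With \eqref{induced}, this gives
\[
H^0(\M,\OO(n))=\OO(\Lambda^+)_{n\theta}=\OO(Y\cap\Lambda^+)_{n\theta}
\]
for $n$ sufficiently large and divisible. Here $\OO(n)$ is defined by the weight of the model. For such $n$, the space $\K[\Lambda]_{n\theta}$ surjects onto $H^0(\M,\OO(n))$. This surjection factors through $\K[Y_0]_{n\theta}$, which embeds in $\OO(Y\cap\Lambda^+)_{n\theta}$. Hence $H^0(\M,\OO(n))=\K[Y_0]_{n\theta}$.

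So $\M$ is the quotient by $H$ of the $\theta$-semistable locus of $Y_0$, and $\M^\circ$ is the image of $Y\cap\Lambda^s$. The variety $Y_0$ is closed in a representation space of a quiver with group $H$. By King's criterion it has only finitely many semistable loci as the weight varies. Proposition~\ref{finitelist} completes the proof.
\end{proof}

\section{Orbits of Arbitrary Codimension}

We now fix $Q$ and $\beta$, and we may assume that $\beta$ is sincere. Put $c=c(\beta)$ and $R=\SI(Q,\beta)$. By Rosenlicht's theorem, the field $\mathcal K$ of invariant rational functions on $\rep_\beta(Q)$ has transcendence degree $c$.

A \emph{prime} will mean an irreducible homogeneous semi-invariant, taken up to a scalar. As in \cite{PPW}, the primes correspond to the $\GL_\beta$-stable prime divisors, and every homogeneous semi-invariant is a product of primes.

\subsection{Divisors}
We first choose a moduli space which sees all the primes.

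\begin{lem}\label{maximal}
There is a weight $\theta$ with the following properties. The unstable locus has codimension at least two. The variety $\widehat\M=\M(Q,\beta,\theta)$ has function field $\mathcal K$. The zero set of every prime has an image of dimension at least $c-1$ in $\widehat\M$.
\end{lem}
\begin{proof}
Say that a finite subset of $\mathcal K$ \emph{detects} a prime $f$ if its elements are regular at the generic point of $\{f=0\}$ and their restrictions generate a field of transcendence degree at least $c-1$.

Every prime is detected by some subset. Indeed, restrict the valuation of $f$ to $\mathcal K$. The transcendence degree of the extension of residue fields is at most that of $\K(\rep_\beta(Q))$ over $\mathcal K$, which is $\dim\rep_\beta(Q)-c$. Moreover, a set of generators of $\mathcal K$ detects all but finitely many primes, by generic smoothness. So we can choose finitely many subsets which together detect every prime, and one of which generates $\mathcal K$.

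Write each subset as $\{s_1/s_0,\dots,s_k/s_0\}$, with polynomials $s_i$ having no common factor. The $s_i$ are semi-invariants of one weight. Let $\theta$ be the sum of these weights over the chosen subsets. The products formed by taking one $s_i$ from each subset have weight $\theta$ and no common factor. This gives the first property. Each $s_i/s_0$ is a ratio of two such products. If its subset detects $f$, the denominator can be chosen prime to $f$. This gives the other two properties.
\end{proof}

Fix such a $\theta$. The zero set of a prime either dominates $\widehat\M$ or dominates a prime divisor of $\widehat\M$. In the first case we call the prime \emph{horizontal}. A nonzero element of $\mathcal K$ has order zero along every horizontal prime. So the horizontal primes have linearly independent weights, and there are finitely many of them, say $y_1,\dots,y_\ell$.

Since $\widehat\M$ is smooth in codimension one, Weil divisors on $\widehat\M$ pull back to divisors on $\rep_\beta(Q)$. This pullback is injective because $\pi$ is surjective. For a divisor $D$, let $t_D$ be a rational semi-invariant with divisor $\pi^*D$.

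\begin{lem}\label{squarefree}
For a prime divisor $D$ of $\widehat\M$, the polynomial $t_D$ is squarefree. It is a prime if $D$ meets $\widehat\M^\circ$.
\end{lem}
\begin{proof}
Over $\widehat\M^\circ$ the map $\pi$ is smooth with irreducible fibres. This proves the second statement.

Otherwise, apply (L) at a general point of $D$, and write $E=E^H\oplus E_1$. Then $\dim E^H=c-1$. So $\K[E_1]^H$ is a normal, positively graded domain of dimension one. It is therefore a polynomial ring $\K[t]$, and $t$ is an \'etale local equation of $D$. It remains to see that $t$ is squarefree on $E_1$. Note that $t$ is an invariant of least positive degree, and that this degree is at least two.

Suppose that the local quiver has a loop at a vertex of dimension at least two. Then $t$ is proportional to $\mathrm{tr}(z^2)$, where $z$ is the traceless part of the loop. This quadratic form has rank at least three. If there is no such loop, then $E_1$ is the representation space of a quiver without loops. Now $t$ is the trace along a shortest oriented cycle, so it has degree at most one in each coordinate. In both cases $t$ is squarefree.
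\end{proof}

\subsection{Generators and Relations}
Sending $D$ to the weight of $t_D$ defines a homomorphism from $\Cl(\widehat\M)$ to the group of weights. It is injective: if $t_D\in\mathcal K$, then $D$ is the divisor of $t_D$ on $\widehat\M$. So $\Cl(\widehat\M)$ is free of finite rank. Multiplication by $t_D$ identifies $H^0(\widehat\M,\OO(D))$ with the weight space of $R$ having the weight of $t_D$. Choosing the $t_D$ multiplicatively on a basis of the class group, we obtain
\[
S:=\bigoplus_{\sigma\in\Cl(\widehat\M)}R_\sigma\cong\Cox(\widehat\M).
\]
This ring is finitely generated, since it is the ring of invariants of a diagonalizable group acting on $R$. For effective $D$, the element $t_D$ is the canonical section of $D$.

Let $D_1,\dots,D_s$ be the prime divisors contained in $\widehat\M\setminus\widehat\M^\circ$. Put $t_i=t_{D_i}$, and factor $t_i=x_{i1}\cdots x_{ir_i}$ into primes. By Lemma~\ref{squarefree}, the $x_{ij}$ are pairwise distinct.

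\begin{proof}[Proof of Theorem~\ref{ThmB}]
Call a monomial in the $x_{ij}$ and $y_l$ \emph{reduced} if no product $x_{i1}\cdots x_{ir_i}$ divides it. By Lemma~\ref{squarefree}, every prime other than the $x_{ij}$ and $y_l$ lies in $S$. So the reduced monomials span $R$ over $S$.

Suppose that the weights of two reduced monomials differ by an element of $\Cl(\widehat\M)$. Then the divisor of their ratio is a pullback. So the $y_l$ do not occur in the ratio, and the exponent of $x_{ij}$ in it is independent of $j$. Since both monomials are reduced, they are equal. Thus the reduced monomials form a basis of $R$ over $S$. They also span the algebra displayed in Theorem~\ref{ThmB} over $S$. The natural map from that algebra to $R$ is therefore an isomorphism.

The pair $(\widehat\M,\widehat\M^\circ)$ determines $S$, and it determines the $t_i$ up to scalars. The scalars can be absorbed into the $x_{i1}$. By Theorem~\ref{pairs}, the data $(S;t_1,\dots,t_s)$ come from a finite list.

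Finally, suppose that $S$ has a presentation with $g$ generators and $h$ relations. Then $R$ has one with $g+\ell+\sum r_i$ generators and $h+s$ relations. Since $\dim R\ge\dim S+\ell+\sum r_i-s$, the last statement follows.
\end{proof}

\begin{rmk}\label{ci}
The elements $x_{i1}\cdots x_{ir_i}-t_i$ are homogeneous for the grading by polynomial degree. They form a regular sequence, since their leading monomials involve disjoint sets of variables. Hence $R$ is a complete intersection if and only if $S$ is.
\end{rmk}

\section{Examples}
The first example shows how the grading enters the proof of Theorem~\ref{ThmA}. The second shows that the integers $r_i$ in Theorem~\ref{ThmB} are not bounded.

\subsection{Example 1}
Let $Q$ have one arrow $1\to2$ and four arrows $2\to3$. Take $\beta=(1,3,1)$ and $\theta=(1,1,-4)$. The moduli space is the variety of flags $V_1\subset V_2\subset V_3^4=\K^4$. Here $(\beta,e_2)=1$, and the vertex $2$ is neither a sink nor a source. Lemma~\ref{reflect} replaces $V_2$ with $V_1\oplus(V_3^4/V_2)$. The new dimension vector $(1,2,1)$ lies in the fundamental set. The two lines at the vertex $2$ sit in different degrees, so the new modules are no longer representations of $Q$.

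\subsection{Example 2}\label{five}
Consider the five-subspace quiver with $\beta=(1,1,1,1,1;2)$. Then $c(\beta)=2$, and $\SI(Q,\beta)$ is the Pl\"ucker ring $S$ of $\Gr(2,5)$, generated by the minors $p_{ij}=\det(v_i,v_j)$. This is the Cox ring of the del Pezzo surface of degree five \cite{BP}.

Now replace the central vertex by an oriented path of $r$ arrows $A_1,\dots,A_r$ between two-dimensional spaces. Attach $v_1,v_2$ to its first vertex and $v_3,v_4,v_5$ to its last. The codimension is still two. The primes $x_0=\det(v_1,v_2)$ and $x_j=\det A_j$ all lie over the curve $p_{12}=0$, and
\[
\SI(Q,\beta)\cong S[x_0,\dots,x_r]/(x_0x_1\cdots x_r-p_{12}).
\]

\section{The Case of Codimension at Most Two}

From now on $Q$ is acyclic. Its moduli spaces are then projective and unirational.

\begin{lem}\label{curve}
If $\dim\M=1$, then $\M\cong\PP^1$ and $\M\setminus\M^\circ$ has at most three points.
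\end{lem}
\begin{proof}
By Lemma~\ref{product} we may assume that $\beta$ is stable. Since $\M$ is normal and unirational, $\M^\circ$ is $\PP^1$ with some number $s$ of points removed.

The moduli space of stable representations is defined over $\Z$. Reineke \cite{Rei06} proved that its number of $\mathbb F_q$-points is given by one polynomial in $q$, for all prime powers $q$. Spreading out shows that this polynomial equals $q+1-s$ for infinitely many $q$, and hence for all $q$. Taking $q=2$ gives $s\le3$.
\end{proof}

When $c(\beta)=1$, we thus have $S=\K[p,q]$, and the $t_i$ are at most three pairwise independent linear forms. Theorem~\ref{ThmB} then gives a polynomial ring or a trinomial hypersurface, in agreement with \cite{PW}.

The next lemma is known from \cite{BLV}. We include a short proof.

\begin{lem}\label{smooth}
If $\dim\M=2$, then $\M$ is smooth.
\end{lem}
\begin{proof}
By (L), it suffices to treat a two-dimensional affine quotient $\M(Q',\delta,0)$, where $Q'$ may have cycles. A one-dimensional affine quotient is a normal cone, hence an affine line. So by Lemma~\ref{product} we may assume that $\delta$ is sincere and is the dimension vector of a simple representation.

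Then $Q'$ is strongly connected. Its first Betti number $b$ is at least two, since simple representations of an oriented cycle depend on at most one parameter. The thin sincere representations with all arrows nonzero are simple and depend on $b$ parameters. Adding a representation with zero arrows, we get a $b$-dimensional subset of $\M(Q',\delta,0)$. So $b=2$ and this subset is dense, which forces $\delta$ to be thin. The quiver $Q'$ is an oriented cycle with one oriented path attached, and it has exactly two simple oriented cycles. Their traces generate the invariants, so the quotient is an affine plane.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmC}]
Assume first that $c(\beta)=2$. Then $\widehat\M$ is a smooth rational surface with finitely generated Cox ring. By \cite{HK}, its effective cone is rational polyhedral and its nef divisors are semiample. The section ring of a divisor class $\sigma$ is $\bigoplus_nR_{n\sigma}$. So the contraction defined by a semiample class has a quiver moduli space as its target.

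Let $C$ be an irreducible curve with $C^2<0$, and let $A$ be ample. The class $(-C^2)A+(A\cdot C)C$ is nef and big, and it contracts $C$ and no other curve. The target is smooth by Lemma~\ref{smooth}, so $C$ is a $(-1)$-curve. If the Picard number is at least three, then negative curves span the effective cone, and the anticanonical class is ample. Otherwise $\widehat\M$ is $\PP^2$, $\PP^1\times\PP^1$ or the blow-up of $\PP^2$ at a point. In all cases $\widehat\M$ is a del Pezzo surface.

Suppose that its degree is at most four. Then it has a conic bundle with at least four singular fibres. Let $\sigma$ be the class of a fibre. The quotient map to $\M(Q,\beta,\sigma)=\PP^1$ has at least four reducible fibres. By (L) these lie over points outside the open stratum, contradicting Lemma~\ref{curve}.

So the degree is at least five. If it is at least six, then $\widehat\M$ is toric and $S$ is a polynomial ring. If it is five, then $S$ is the Pl\"ucker ring of $\Gr(2,5)$ \cite{BP}, which is not a complete intersection. Remark~\ref{ci} gives the statement about $\SI(Q,\beta)$.

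Now let $\M$ be any two-dimensional moduli space. By Lemmas~\ref{product} and~\ref{curve}, it is $\PP^2$ or $\PP^1\times\PP^1$, or we may assume that $\beta$ is stable with $c(\beta)=2$. In the last case, every prime divisor of $\M$ is dominated by the zero set of a prime, so it also appears as a divisor on $\widehat\M$. The birational map $\M\dashrightarrow\widehat\M$ therefore contracts no curve, and its inverse is a morphism. Thus $\M$ is a blow-down of $\widehat\M$, and it is del Pezzo of degree at least five.

Conversely, every such surface is a blow-down of the one of degree five. Hence it is a moduli space for the five-subspace quiver of Subsection~\ref{five}.
\end{proof}

\section{Weight Spaces of a Given Dimension}

In this section we prove Theorem~\ref{ThmD}. Let $V$ and $X$ have dimension vectors $\alpha$ and $\beta$. The map
\[
d^V_X:\bigoplus_x\Hom(V_x,X_x)\to\bigoplus_a\Hom(V_{ta},X_{ha}),\qquad
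\varphi\mapsto\big(\varphi_{ha}V(a)-X(a)\varphi_{ta}\big)_a,
\]
has kernel $\Hom(V,X)$ and cokernel $\Ext^1(V,X)$. When $\langle\alpha,\beta\rangle=0$, put $\Delta(V,X)=\det d^V_X$. We use the following results of Derksen and Weyman \cite{DW00,DW11}.
\begin{itemize}
\item[(D1)] The $\Delta(V,-)$ span $\SI(Q,\beta)_{\langle\alpha,-\rangle}$, and the $\Delta(-,X)$ span $\SI(Q,\alpha)_{-\langle-,\beta\rangle}$. These spaces have the same dimension, written $\alpha\circ\beta$. If $\beta$ is sincere, all nonzero weight spaces of $\SI(Q,\beta)$ have the first form. If $\alpha$ is sincere, all those of $\SI(Q,\alpha)$ have the second form.
\item[(D2)] If $\alpha\circ\beta=1$, then $(m\alpha)\circ(n\beta)=1$ for all $m,n\ge1$.
\end{itemize}

Put $N=\alpha\circ\beta\ge1$ and $\vartheta=-\langle-,\beta\rangle$. Let $d(\alpha,\beta)=\dim\M(Q,\beta,\langle\alpha,-\rangle)$. This is the order of growth of
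\[
n\longmapsto(n\alpha)\circ\beta=\dim\SI(Q,n\alpha)_\vartheta.
\]
With $f(N)=\max(N-1,2N-6)$, we must prove that $d(\alpha,\beta)\le f(N)$. We do so by showing that a general $X$ is nearly determined by the divisor $\Delta(-,X)=0$, which moves in a projective space of dimension $N-1$.

\subsection{Reductions}

\begin{lem}\label{reduction}
It is enough to prove $d(\alpha,\beta)\le f(N)$ when $\alpha$ is sincere and $\vartheta$-stable, and the $\vartheta$-unstable locus of $\rep_\alpha(Q)$ has codimension at least two.
\end{lem}
\begin{proof}
We use induction on $|Q_0|$, and then on $\sum\alpha_x$. The case $\alpha=0$ is trivial. If $\alpha$ is not sincere, we restrict $Q$ and $\vartheta$ to its support and apply (D1).

If $\alpha$ is not stable, then $\alpha=\alpha_1+\alpha_2$ with both terms nonzero, $\alpha_1\hookrightarrow\alpha$ and $\vartheta(\alpha_1)=0$. By (S1), $n\alpha_1\hookrightarrow n\alpha$ for all $n$. Hence every $\Delta(V,-)$ with $\dv V=n\alpha$ factors accordingly. So $N_i=\alpha_i\circ\beta\ge1$, and $d(\alpha,\beta)\le d(\alpha_1,\beta)+d(\alpha_2,\beta)$. Hopf's lemma gives $N\ge N_1+N_2-1$. We conclude from $f(N_1)+f(N_2)\le f(N_1+N_2-1)$.

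Suppose now that $\alpha$ is sincere and that the zero set of a prime $g$ is unstable. Write a nonzero element of weight $\vartheta$ as $g^as$ with $s$ prime to $g$. If $g'$ had the weight of $g$ without being proportional to it, then $(g')^as$ would have weight $\vartheta$ and be prime to $g$. This is impossible, so $g$ spans its weight space.

By (D1), $g=\Delta(-,E)$ for a general $E$ of some dimension $\varepsilon$ with $\alpha\circ\varepsilon=1$. Since $g$ is irreducible and $\alpha$ is sincere, $E$ is $\langle\alpha,-\rangle$-stable. By (D2) its moduli space is a point, so $\Ext^1(E,E)=0$. By Schofield \cite{Sch91}, the $V$ with $\Hom(V,E)=\Ext^1(V,E)=0$ form the category of representations of an acyclic quiver $Q'$ with $|Q_0|-1$ vertices. Moreover, the open set $\Delta(-,E)\ne0$ in $\rep_{n\alpha}(Q)$ is
\[
\GL_{n\alpha}\times^{\GL_{n\alpha'}}\rep_{n\alpha'}(Q'),
\]
where $\alpha'$ corresponds to $\alpha$. Let $\vartheta'$ be the restriction of $\vartheta$. Then $\SI(Q,n\alpha)_\vartheta\subseteq\SI(Q',n\alpha')_{\vartheta'}$. Equality holds for $n=1$, because the open set then contains the semistable locus. So we can apply the induction hypothesis to the support of $\alpha'$ in $Q'$.
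\end{proof}

We keep these hypotheses until the proof of Theorem~\ref{ThmD}(1) is complete. Let $G=\GL_\alpha$, and let $U\subseteq\rep_\alpha(Q)$ be the semistable locus. Let $\Omega\subseteq\rep_\beta(Q)$ be the dense open set of those $X$ such that $\Delta(-,X)\neq0$ and every subrepresentation of $X$ has a dimension vector $\gamma\hookrightarrow\beta$.

\subsection{Singularities of the Divisor}
Studying $\Hom(V,X)$ through kernels and cokernels is the method of Schofield \cite{Sch92} and of Belkale \cite[Appendix]{DW11}. Stability gives a strong restriction on them.

\begin{lem}\label{key}
Let $V\in U$ and $X\in\Omega$. Let $K$ be a subrepresentation of $V$ and $C$ a quotient of $X$, of dimensions $\kappa=\alpha-\gamma$ and $\zeta=\beta-\gamma$ with $\gamma\ne0$.
\begin{enumerate}
\item We have $\ext(\kappa,\zeta)=0$. In particular, $\langle\kappa,\zeta\rangle\ge0$.
\item If $\langle\kappa,\zeta\rangle=0$, then $\Ext^1(K,C)=0$.
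\end{enumerate}
\end{lem}
\begin{proof}
Let $V'$ be any semistable representation of dimension $n\alpha$. By (D1), $\Ext^1(V',X')=0$ for some $X'$ of dimension $m\beta$ with $m\ge1$. By (S1), $X'$ has a quotient of dimension $m\zeta$. Therefore
\begin{equation}\label{star}
\langle\dv K',\zeta\rangle\ge0\quad\text{for every subrepresentation }K'\subseteq V'.
\end{equation}
Applied to the subrepresentations of $K$, this gives (1) by (S2).

Assume now that $\langle\kappa,\zeta\rangle=0$ and $\kappa\ne0$. Choose $\kappa_1\hookrightarrow\kappa$ with $\langle\kappa_1,\gamma\rangle$ minimal, and with $\kappa_1$ maximal subject to this. Put $\rho=\kappa-\kappa_1$. Then $\langle\rho',\gamma\rangle>0$ for every nonzero $\rho'\hookrightarrow\rho$. We first show that $\kappa_1=0$.

Suppose that $\rho_x>0$. In a general representation of dimension $\rho$, a nonzero vector at $x$ generates a subrepresentation of some dimension $\rho'\hookrightarrow\rho$, and $0<\langle\rho',\gamma\rangle\le\gamma_x$. So $n\gamma-\rho$ is a dimension vector for large $n$. By (S2), $\ext(\rho,n\gamma-\rho)=0$ for large $n$. Hence $(n+1)\rho\hookrightarrow n(\rho+\gamma)$.

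Choose $K_1\subseteq K$ of dimension $\kappa_1$ and apply this to $(V/K_1)^n$. We find a subrepresentation of $V^n$ of dimension $n\kappa+\rho$. By \eqref{star}, $\langle\rho,\zeta\rangle\ge0$, and so $\langle\kappa_1,\zeta\rangle\le0$. Also $\langle\kappa_1,\gamma\rangle=-\ext(\kappa,\gamma)\le0$. The sum of these two numbers is $-\vartheta(K_1)\ge0$, so both vanish. Thus $\kappa_1\hookrightarrow\kappa\hookrightarrow\alpha$ and $\vartheta(\kappa_1)=0$. Since $\alpha$ is stable and $\kappa_1\ne\alpha$, we get $\kappa_1=0$.

We now know that $\ext(\kappa,\gamma)=0$, and that $\langle\kappa',\gamma\rangle>0$ for all nonzero $\kappa'\hookrightarrow\kappa$. Let $n$ be large and let $I$ be general of dimension $n\gamma$. A general representation of dimension $\kappa$ embeds in $I$. Indeed, a generic kernel of dimension $\kappa'\ne0$ would give, by (S3),
\[
\ext(\kappa,n\gamma)=-\langle\kappa',n\gamma-\kappa+\kappa'\rangle<0.
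\]

Since $n\kappa\hookrightarrow n\alpha$, we may take $I$ to be a quotient of some $V'$ of dimension $n\alpha$ with $\Delta(V',X)\ne0$. Let $K''\subseteq I$ be any subrepresentation of dimension $\kappa$. Its preimage $\widetilde K\subseteq V'$ has dimension $(n+1)\kappa$ and satisfies $\Ext^1(\widetilde K,C)=0$. So $\Hom(\widetilde K,C)=0$, and hence $\Delta(K'',C)\ne0$.

Thus the projective variety $\Gr_\kappa(I)$ of such subrepresentations maps into the affine open subset $\Delta(-,C)\ne0$ of $\M(Q,\kappa,-\langle-,\zeta\rangle)$. Its image is finite and dense, so this moduli space is a point. Hence $\Delta(-,C)$ vanishes at no semistable point. By \eqref{star}, $K$ is semistable for this weight. This proves (2).
\end{proof}

\begin{prop}\label{theta}
Let $X$ be general, and let $\Theta\subseteq U$ be the hypersurface $\Delta(-,X)=0$. There is a closed subset $Z\subseteq U$ of codimension at least four with the following property. The scheme $\Theta\setminus Z$ is smooth, except along a smooth subvariety of codimension three in $U$, where it has transversal $A_1$ singularities. In particular, $\Theta$ is normal.
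\end{prop}
\begin{proof}
Let $\I$ be the scheme of triples $(V,X,[\varphi])$ with $V\in U$, $X\in\Omega$ and $0\ne\varphi\in\Hom(V,X)$ up to a scalar. It is defined by $d^V_X\varphi=0$, and its expected dimension is $e=\dim U+\dim\Omega-1$.

The triples where $\varphi$ has rank vector $\gamma$ form an open subset $\I_\gamma$ of a vector bundle over a homogeneous space. Put $\kappa=\alpha-\gamma$ and $\zeta=\beta-\gamma$. The maps $\varphi$ of rank $\gamma$ depend on $\sum_x(\alpha_x\beta_x-\kappa_x\zeta_x)$ parameters. Each imposes $\sum_a(\alpha_{ta}\beta_{ha}-\kappa_{ta}\zeta_{ha})$ linear conditions on $(V,X)$. So a non-empty $\I_\gamma$ is irreducible, with
\begin{equation}\label{strata}
\dim\I_\gamma=e-\langle\kappa,\zeta\rangle.
\end{equation}
After a local choice of bases, $(K,C)=(\ker\varphi,\coker\varphi)$ defines a smooth map from $\I_\gamma$ to $P=\rep_\kappa(Q)\times\rep_\zeta(Q)$. The differential of the equations of $\I$ has cokernel $\Ext^1(K,C)$. Let $\Sigma\subseteq\I$ be the locus where this cokernel is nonzero.

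\emph{Step 1: $\dim\Sigma\le e-3$.} By Lemma~\ref{key}(1), $\Sigma$ meets each $\I_\gamma$ in a proper closed subset. This suffices when $\langle\kappa,\zeta\rangle\ge2$. When $\langle\kappa,\zeta\rangle=0$, the intersection is empty by Lemma~\ref{key}(2).

Suppose that $\langle\kappa,\zeta\rangle=1$ and that $\Sigma$ contains a divisor of $\I_\gamma$. This divisor dominates a prime divisor $D\subseteq P$ on which $\dim\Hom(K,C)\ge2$. Form the scheme $\I'$ of triples $(K,C,[\psi])$ over $P$. Its expected dimension is $\dim P$, and \eqref{strata} holds for it with $e$ replaced by $\dim P$.

The generic dimension of $\Hom(K,C)$ is one. So $\I'$ has a component which maps birationally onto $P$. In it, choose a subvariety $D'$ of dimension $\dim P-1$ which dominates $D$. Over a dense open subset of $D$, the scheme $\I'$ is a projective bundle of dimension at least $\dim P$. So a general point of $D'$ lies on two components of $\I'$. At this point $K'=\ker\psi$ and $C'=\coker\psi$ therefore satisfy $\Ext^1(K',C')\ne0$.

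The pair $(K,C)$ is general in $D$, so it comes from a point of $\I$. Hence Lemma~\ref{key} applies to $K'$ and $C'$. By \eqref{strata}, $\langle\dv K',\dv C'\rangle\le1$. The value $0$ contradicts Lemma~\ref{key}(2). If the value is $1$, then $D'$ is dense in its rank stratum, and this contradicts Lemma~\ref{key}(1).

\emph{Step 2: the fibre over a general $X$.} By \eqref{strata}, Step 1 and generic smoothness, the fibre $\I_X$ is a local complete intersection of dimension $\dim U-1$. It is smooth outside a subset of codimension three, so it is normal.

The map $\I_X\to\Theta$ is proper and surjective, and its fibres are projective spaces. So each irreducible component of $\I_X$ is the full preimage of a connected component of $\Theta$. The map is an isomorphism over the locus $\dim\Hom(V,X)=1$, and this locus is dense by a dimension count. It follows that for $h\ge2$, the locus $\dim\Hom(V,X)\ge h$ has codimension at least $h+1$ in $U$.

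Remove from $U$ a suitable closed set of codimension four. Then $\I_X$ is smooth, $\dim\Hom(V,X)\le2$, and equality holds on a smooth subvariety $Y$ of pure codimension three. The scheme $\Theta$ is smooth outside $Y$.

Near $V\in Y$, the matrix $d^V_X$ is equivalent to the sum of an identity matrix and a $2\times2$ matrix $A$ which vanishes on $Y$. The image of $dA$ has dimension at most three. Smoothness of $\I_X$ along the fibre over $V$ says that the annihilator of this image contains no tensor of rank one. So the annihilator is a line spanned by a tensor of rank two. The determinant is then nondegenerate on the image of $dA$. By the Morse lemma, $\det A=0$ has a transversal $A_1$ singularity along $Y$.
\end{proof}

\subsection{Recovering the Representation}
Let $\V_x$ be the tautological $G$-equivariant bundles on $\rep_\alpha(Q)$. Let $X$ be any representation for which $\Delta(-,X)$ is defined and nonzero. The transpose of $d^V_X$ gives an exact sequence
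\begin{equation}\label{presentation}
0\to\bigoplus_a\V_{ta}\otimes X_{ha}^*\to\bigoplus_x\V_x\otimes X_x^*\to L_X\to0.
\end{equation}
The sheaf $L_X$ is Cohen--Macaulay and is supported on $\Delta(-,X)=0$. The functor $X\mapsto L_X$ is exact.

The weight argument in the next lemma is a case of Teleman's method, which was applied to quiver moduli in \cite{BBFPR}.

\begin{lem}\label{vanishing}
For all vertices $x,y$, the bundle $\mathcal E=\V_x^*\otimes\V_y$ satisfies $H^1(U,\mathcal E)^G=0$.
\end{lem}
\begin{proof}
The complement of $U$ is a finite union of smooth Harder--Narasimhan strata $T$. They can be added to $U$ one at a time, so that each is closed in the resulting open set \cite{Rei03}. The space $\rep_\alpha(Q)$ is affine. So it suffices to show that the local cohomology $H^2_T(\mathcal E)^G$ vanishes for each $T$.

This is automatic when $T$ has codimension at least three. Let $T$ have codimension two and normal bundle $\mathcal N$. The local cohomology sheaf is filtered by the bundles
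\[
\mathcal E\otimes\textstyle\bigwedge^2\mathcal N\otimes\Sym^j\mathcal N\qquad(j\ge0).
\]
We show that these have no nonzero invariant sections on $T$.

Let $V\in T$. Let $V'$ be the first step of its Harder--Narasimhan filtration, and put $V''=V/V'$. Then $\Hom(V',V'')=0$. So the representations having a subrepresentation of dimension $\dv V'$ form a subvariety of codimension $\dim\Ext^1(V',V'')$. They are all unstable, so this dimension is at least two.

The point $V_0=V'\oplus V''$ lies in $T$. The fibre of $\mathcal N$ at $V_0$ surjects onto $\Ext^1(V',V'')$, because $V'$ deforms along $T$. Hence this fibre equals $\Ext^1(V',V'')$.

Let $\lambda(t)$ act by $t$ on $V'$ and trivially on a complement. Then $\lambda(t)V\to V_0$ as $t\to0$. At $V_0$, the weight of $\lambda$ on $\mathcal N$ is $-1$, and its weights on $\mathcal E$ are at most $1$. So all its weights on the displayed bundles are negative. An invariant section $s$ satisfies $s(\lambda(t)V)=\lambda(t)s(V)$, and this has a limit at $t=0$. Therefore $s(V)=0$.
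\end{proof}

\begin{lem}\label{faithful}
A self-extension of $X$ splits if the induced self-extension of $L_X$ splits over $U$.
\end{lem}
\begin{proof}
Since $G$ is reductive, we may take the splitting to be equivariant. By Lemma~\ref{vanishing}, it lifts to a map of the presentations \eqref{presentation} over $U$. This map extends to $\rep_\alpha(Q)$, because the complement of $U$ has codimension at least two. It still induces a splitting, since $L_X$ has no sections supported in codimension two.

As $\alpha$ is sincere and $Q$ is acyclic, the paths from $x$ to $y$ form a basis of $\Hom_G(\V_x,\V_y)$, by \cite{LP}. So the exact functor $\Hom_G(\bigoplus_x\V_x,-)$ turns \eqref{presentation} into the standard projective resolution of the right $\K Q$-module $X^*$. This functor therefore recovers $X^*$ from $L_X$, naturally in $X$. The lemma follows.
\end{proof}

\subsection{Main Result}

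\begin{proof}[Proof of Theorem~\ref{ThmD}]
(1) After restricting to the support of $\beta$, we have $\sigma=\langle\alpha,-\rangle$ by (D1). We may then assume the hypotheses of Lemma~\ref{reduction}. Put $\M=\M(Q,\alpha,\vartheta)$.

Let $X$ be general, and consider the rational map $X'\mapsto[\Delta(-,X')]\in\PP^{N-1}$. Let $F$ be a smooth neighbourhood of $X$ in its fibre. The tangent space $T_XF$ has codimension at most $N-1$ in $\rep_\beta(Q)$. So its image in $\Ext^1(X,X)$ has dimension at least $c(\beta)-N+1$.

All points of $F$ define the same divisor $\Theta\subseteq U$. On the smooth locus $\Theta_{\rm sm}$, the sheaves $L_{X'}$ form a family $\mathcal L$ of equivariant line bundles. Consider its Kodaira--Spencer map
\[
k:T_XF\to H^1(\Theta_{\rm sm},\OO)^G.
\]
If $k(\xi)=0$, then the self-extension of $L_X$ defined by $\xi$ splits over $\Theta_{\rm sm}$. It then splits over $\Theta$, since $\Theta$ is normal and the sheaves are Cohen--Macaulay. By Lemma~\ref{faithful}, $\xi$ maps to zero in $\Ext^1(X,X)$. Hence $k$ has rank at least $c(\beta)-N+1$.

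By Proposition~\ref{theta}, the local class groups of $(\Theta\setminus Z)\times F$ are killed by $2$. So $\mathcal L^{\otimes2}$ extends to a line bundle on this scheme, and every class $2k(\xi)$ comes from $H^1(\Theta\setminus Z,\OO)$. This group equals $H^1(\Theta,\OO)$, because $\Theta$ is Cohen--Macaulay and $Z\cap\Theta$ has codimension at least three in it. Taking invariants in the sequence which defines $\OO_\Theta$, we obtain
\[
c(\beta)-N+1\le\dim H^1(\Theta,\OO)^G\le h^1(\M,\OO)+h^2(\M,\OO(-1)).
\]

The variety $\M$ is unirational with rational singularities, so $h^1(\M,\OO)=0$. If $\dim\M<2$, the second term is zero. If $\dim\M>2$, it is zero by Kodaira vanishing. If $\dim\M=2$, then $\M$ is del Pezzo of degree at least five by Theorem~\ref{ThmC}, and so $h^0(\omega_\M^{-1})\ge6$. The second term is then $g=h^0(\omega_\M(1))$. If $g>0$, Hopf's lemma gives $N\ge g+5$.

In every case $c(\beta)\le\max(N-1,2N-6)$. Since $d(\alpha,\beta)\le c(\beta)$, this proves (1).

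(2) The algebra is the section ring of an ample line bundle on $\M(Q,\beta,\sigma)$ with $N$ independent sections. By (1) and Theorem~\ref{ThmA}, finitely many varieties occur. So it suffices to show that a fixed moduli space $\M=U\git\GL_\beta$ carries finitely many ample line bundles $L$ with $h^0(L)=N$. Here $U$ now denotes the semistable locus in $\rep_\beta(Q)$.

The pullback of $L$ to $U$ is trivial and is linearized by a weight, which determines $L$. This weight lies in the monoid $\Gamma$ of those $\chi$ for which the elements of the spaces $\OO(U)_{n\chi}$, $n\ge1$, have no common zero. The algebra $\OO(U)^{\SL_\beta}$ is a localization of $\SI(Q,\beta)$ at one element, so it has finitely many homogeneous generators. For each point of $U$, take the cone spanned by the weights of the generators which do not vanish there. Then $\Gamma$ is the set of lattice points in the intersection of these finitely many cones. Hence $\Gamma$ has finitely many generators $\chi_1,\dots,\chi_r$. Choose $m\ge1$ so that each $m\chi_i$ descends to a globally generated line bundle.

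Suppose that there are infinitely many $L$, and write their weights as $\sum n_i\chi_i$ with $n_i\ge0$. By Dickson's lemma, two non-isomorphic bundles $L,L'$ have all differences $n'_i-n_i$ non-negative and divisible by $m$. Then $L'\otimes L^{-1}$ is nontrivial and globally generated, so it has at least two independent sections. Hopf's lemma gives $h^0(L')>h^0(L)$, a contradiction.

(3) Let $N=3$, $\M=\M(Q,\beta,\sigma)$ and $L=\OO(1)$. By (1), $\M$ has dimension one or two. In the first case $(\M,L)=(\PP^1,\OO_{\PP^1}(2))$, which gives $2n+1$.

In the second case $\M$ is del Pezzo with $K_\M^2\ge5$, and
\[
h^0(L^n)=1+\tfrac12\big(n^2L^2-nK_\M\cdot L\big).
\]
Thus $L^2-K_\M\cdot L=4$, and both $L^2$ and $-K_\M\cdot L$ are positive. The Hodge index theorem gives $(K_\M\cdot L)^2\ge5L^2$. This forces $L^2=1$ and $K_\M\cdot L=-3$. Hence $h^0(L^n)=\binom{n+2}{2}$.
\end{proof}

\begin{rmk}
Consider the Kronecker quiver with three arrows, with $\beta=(n,n)$ and $\sigma=(1,-1)$. The weight space has as a basis the coefficients of $\det(z_1A_1+z_2A_2+z_3A_3)$. So $N=\binom{n+2}{2}$, while the moduli space has dimension $n^2+1$. For $n=3$ this dimension already exceeds $N-1$. As $n$ grows its ratio to $N$ tends to $2$, so the factor $2$ in Theorem~\ref{ThmD}(1) cannot be lowered.
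\end{rmk}

\end{document}
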